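\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cF{\mathcal{F}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Parabolic equations with nonlinear gradient noise]
{Fully nonlinear parabolic equations with nonlinear gradient noise
in H\"older spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove stochastic counterparts of the Krylov--Safonov
$C^{1+\alpha}$ estimate and of the Evans--Krylov theorem for uniformly
parabolic equations $du=F(t,x,Du,D^{2}u)\,dt+H^{k}(t,Du)\circ dw^{k}_{t}$.
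No smallness or convexity of $H$ is required. If $F$ is convex in $D^2u$
and H\"older in $t$, or affine in $D^2u$ and only measurable in $t$,
Lipschitz initial data produce a unique global classical solution.
In particular, Lipschitz graphs moving by stochastic mean curvature flow
are smooth at all positive times. The gradient estimate fails for some
driving paths whose modulus of continuity is better than the Brownian one.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the regularity and the global classical
solvability of the Cauchy problem in $\bR^{d}$ for the equation
\begin{equation}\label{1.1}
du=F(t,x,Du,D^{2}u)\,dt+H^{k}(t,Du)\circ dw^{k}_{t}.
\end{equation}
Here $F(t,x,p,M)$ is uniformly elliptic and the $w^{k}$ are independent
Wiener processes. We let $H(t,p)$ be random and merely measurable in $t$,
so by \eqref{1.1} we always mean its It\^o form
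\begin{equation}\label{1.2}
du=\big[F(t,x,Du,D^{2}u)
+\tfrac12 (H^{k}_{p^{i}}H^{k}_{p^{j}})(t,Du)u_{x^{i}x^{j}}\big]dt
+H^{k}(t,Du)\,dw^{k}_{t}.
\end{equation}

Linear parabolic theory needs no regularity of the coefficients in time.
Krylov \cite{Kr07} established this in $L_{q}(L_{p})$-spaces for leading
coefficients of class $VMO_{x}$. Stochastic results of the same kind
can be found in \cite{Kr99}, \cite{Kr09}, and \cite{PV}. All of them
require control of the oscillation of the coefficients in $x$.
In a nonlinear equation the coefficients depend on the solution, and
such control has to be proved first. For $H=0$ it comes from the
theorems of Krylov and Safonov \cite{KS} and of Evans and Krylov
\cite{Ev}, \cite{Kr87}. If $H$ is linear in $p$, a random shift of $x$
removes the noise. If $H$ is nonlinear, the noise on its own creates
jumps of $Du$. It also has the same scaling as the diffusion, so it
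is not clear which of the two prevails.

Lions and Souganidis \cite{LS1}, \cite{LS2} constructed global continuous
(pathwise viscosity) solutions of equations like \eqref{1.1}; see
\cite{So} for an account. As far as we know, in the generality of
\eqref{1.1} classical solutions have been obtained only locally in
time, or for noise linear in $Du$ (see \cite{BKMZ}).
For $H=|p|^{2}/2$, Gassiat and Gess \cite{GG} proved bounds for $D^{2}u$
that are finite when certain reflected diffusions are away from zero.
For stochastic mean curvature flow, smooth solutions for a short time
were constructed in \cite{DLN}, and global solutions of class $W^{2}_{2}$
for periodic graphs in \cite{DHR}. Divergence form equations with noise
linear in the gradient are studied in \cite{DG} and \cite{ASV}.
The energy estimates used there are not available for \eqref{1.1}.

We show that the diffusion prevails, however large the noise is.
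With probability one $Du$ is H\"older continuous at all positive times,
with a nonrandom exponent and without any convexity of $F$
(Theorem \ref{t1}). For convex $F$ and for quasilinear equations there
is a unique global classical solution (Theorem \ref{t2}). In the
quasilinear case, as in \cite{Kr07}, only measurability in $t$ is
assumed. As a consequence, the global smoothness theorem of Ecker and
Huisken \cite{EH} for Lipschitz graphs extends to stochastic mean
curvature flow (Corollary \ref{c1}). We work in the whole space and
do not treat $H$ depending on $x$ or $u$.

These facts cannot be deduced from the modulus of continuity of $w$.
In Remark \ref{r3} a path with modulus $\sqrt h\log\log(1/h)$, which is
smaller than L\'evy's modulus $\sqrt{h\log(1/h)}$, produces a jump of
$Du$. What we use is that Brownian oscillations have parabolic size
\emph{on average over dyadic scales}, at all times simultaneously.

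Our main tool is a maximum principle for $|Du|^{2}+2\varepsilon\psi$,
where $\psi$ is a function of quantities conserved by the noise. It shows
that an almost extremal value of $Du$ must be close to a vector of
difference quotients of $u$ at an earlier time. Hence the smallest ball
containing the values of $Du$ shrinks at each scale where the noise has
parabolic size. Once $Du$ is H\"older continuous, the characteristics of
the noise do not cross on time intervals long enough to estimate $D^2u$.

Several ingredients are borrowed. Stochastic characteristics are used
in \cite{Ku} and \cite{LS1}. Bernstein's method for viscosity solutions
is due to Barles \cite{Ba}, and we combine it with a matrix inequality
of Ishii and Lions \cite{IL}. Shrinking a ball that contains the range
of a map is an idea of Caffarelli \cite{Ca82}. Barriers in slanted
cylinders come from \cite{KS}. Describing a solution by a local expansion
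in time follows Davie \cite{Da}.

The results are stated in Section \ref{s2}. In Sections \ref{s3} and
\ref{s4} they are derived from two deterministic estimates, Lemmas
\ref{l31} and \ref{l41}. The maximum principle is the subject of Section
\ref{s5}. The two estimates are proved in Sections \ref{s6} and \ref{s7}.

We use the following notation. The set of symmetric $d\times d$ matrices
is $\bS$, and $\bS_{\delta}$ consists of those with eigenvalues in
$[\delta,\delta^{-1}]$. We write $a:M=a^{ij}M^{ij}$ and
$$
F[u](t,x)=F(t,x,Du(t,x),D^{2}u(t,x)).
$$
By $B_{r}(x)$ we mean the closed ball, and
$$
B_{r}=B_{r}(0),\quad Q_{r}(t,x)=[t-r^{2},t]\times B_{r}(x),
\quad Q_{r}=Q_{r}(0,0).
$$
Matrices and higher derivatives are measured in the operator norm.
The $C^{k}$-norm is the largest of the suprema of the derivatives of
orders $0,\dots,k$. For $\beta\in(0,1)$, $C^{\beta}$ is the space of
bounded functions that are $\beta$-H\"older in the Euclidean metric.
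Constants $N$ may change from line to line.

\section{Main results}\label{s2}

Let $w^{k}_{t}$, $k=1,2,\dots$, be independent Wiener processes relative
to a complete right-continuous filtration $\{\cF_{t}\}$. Fix constants
$T,K,L_{0}\in(0,\infty)$ and $\delta,\gamma\in(0,1]$.

The function $F(t,x,p,M)$ is predictable in $(\omega,t)$. For all values
of the arguments and all nonnegative $M'\in\bS$ we assume that
\begin{equation}\label{2.1}
\delta\tr M'\le F(t,x,p,M+M')-F(t,x,p,M)\le\delta^{-1}\tr M',
\end{equation}
\begin{equation}\label{2.2}
\begin{gathered}
|F(t,x,0,0)|\le K,\\
|F(t,x,p,M)-F(t,x',p,M)|\le K(1+|p|+|M|)|x-x'|,\\
|F(t,x,p,M)-F(t,x,p',M)|\le K(1+|M|)|p-p'|.
\end{gathered}
\end{equation}
By \eqref{2.1}, the difference of the values of $F$ at two matrices
$M_{1},M_{2}$ equals $a:(M_{1}-M_{2})$ for some $a\in\bS_{\delta}$.

The function $H(t,p)=(H^{k}(t,p))$ is predictable, takes values in
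$\ell_{2}$, and is four times continuously differentiable in $p$.
On each ball in $p$, $H$ and these derivatives are bounded by a constant
independent of $(\omega,t)$. The initial value $u_{0}(x)$ is
$\cF_{0}$-measurable and has Lipschitz constant at most $L_{0}$.

Our first result is in the setting of \cite{LS1}, \cite{LS2}:
$F=F(p,M)$ and $H=H(p)$ are nonrandom, only finitely many $H^{k}$ are
nonzero, and $u_{0}$ is bounded. Replace $w$ in \eqref{1.1} by smooth
paths converging uniformly to $w$. It is proved in those papers
(see also \cite{So}) that the corresponding viscosity solutions converge
locally uniformly to a limit independent of the approximation.
This limit is the \emph{pathwise viscosity solution}.

\begin{theorem}\label{t1}
In the setting just described, almost surely the pathwise viscosity
solution is differentiable in $x$ for all $t>0$, and
\begin{equation}\label{2.3}
|Du(t,x)-Du(s,y)|\le
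\Big(\Theta\,\frac{|x-y|+|t-s|^{1/2}}{t}\Big)^{\alpha}
\end{equation}
for all $0<s\le t\le T$ and $x,y\in\bR^{d}$. Here $\Theta$ is a random
variable with $E\Theta<\infty$, and $\alpha\in(0,1)$ depends only on
$d,\delta,K,L_{0}$, and the bounds for $H$.
\end{theorem}

Now return to general $F$, $H$, and $u_0$. A continuous adapted random
field $u$ on $[0,T]\times\bR^{d}$ is called a \emph{classical solution} if

(i) almost surely, $u(t,\cdot)-u_{0}\to0$ uniformly as $t\downarrow0$;

(ii) for a nonrandom $\beta>0$, almost surely
$Du,D^{2}u\in C^{\beta}([\tau,T]\times\bR^{d})$ for every $\tau\in(0,T)$;

(iii) for each $x$, equation \eqref{1.2} holds on $(0,T]$ in It\^o's sense.

\begin{theorem}\label{t2}
Assume one of the following conditions:

{\rm(a)} $F$ is convex in $M$ (or $F$ is concave in $M$) and
\begin{equation}\label{2.4}
|F(t,x,p,M)-F(s,x,p,M)|\le K(1+|p|+|M|)|t-s|^{\gamma};
\end{equation}

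{\rm(b)} $F$ is affine in $M$.

Then \eqref{1.1} has a unique classical solution with initial value
$u_{0}$. It satisfies $|Du|\le N(d,\delta,K,T,L_{0})$, and \eqref{2.3}
holds with a nonrandom $\alpha>0$ and $E\Theta<\infty$. If $F$ is
independent of $x$, then $|Du|\le L_{0}$.
\end{theorem}

\begin{corollary}\label{c1}
For any $d\ge1$, any $\sigma\in\bR$, and any Lipschitz function $u_{0}$
on $\bR^{d}$, the equation of stochastic mean curvature flow
$$
du=\Big(\delta^{ij}-\frac{u_{x^{i}}u_{x^{j}}}{1+|Du|^{2}}\Big)
u_{x^{i}x^{j}}\,dt+\sigma\sqrt{1+|Du|^{2}}\circ dw_{t}
$$
has a unique classical solution with initial value $u_0$ on every
interval $[0,T]$. Almost surely, it is infinitely differentiable in $x$
for all $t>0$.
\end{corollary}

\begin{remark}
An It\^o equation $du=G[u]\,dt+H^{k}(t,Du)\,dw^{k}_{t}$ has the form
\eqref{1.2} with $F=G-\frac12H^{k}_{p^{i}}H^{k}_{p^{j}}M^{ij}$.
Condition \eqref{2.1} is then the usual stochastic parabolicity
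condition. For example, case (b) covers
$$
du=a^{ij}(t,x,Du)u_{x^{i}x^{j}}\,dt+H^{k}(t,Du)\,dw^{k}_{t}
$$
if $a$ is uniformly Lipschitz in $(x,p)$, $H_{p}$ and $H_{pp}$ are bounded,
and $(a^{ij}-\frac12H^{k}_{p^{i}}H^{k}_{p^{j}})\in\bS_{\delta}$.
Case (a) includes Bellman operators, and Theorem \ref{t1} includes
Isaacs operators.
\end{remark}

\section{Proof of Theorem \ref{t1}}\label{s3}

Fix $L\ge1$ and denote by $\|\cdot\|$ the norm in $C^{3}(B_{3L})$.
For a function $\xi(t,p)$, $t\in\bR$, and an interval $I$ set
$$
\xi^{st}=\xi(t,\cdot)-\xi(s,\cdot),\quad
\osc_{I}\xi=\sup_{s,t\in I}\|\xi^{st}\|,\quad
S_{k}(t)=2^{k}\osc_{[t-4^{-k},t]}\xi .
$$
Our basic condition is that, for some $\Lambda\ge1$ and $m\ge0$,
\begin{equation}\label{3.1}
\sum_{k=1}^{n}S_{k}(t)\le\Lambda(n+m)\quad
\text{for all }t\in\bR,\ n\ge1 .
\end{equation}
It is preserved by mollification in $t$. It also implies that, for every
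$\sigma\in(0,1)$,
\begin{equation}\label{3.2}
\|\xi^{st}\|\le N(\Lambda,m,\sigma)|t-s|^{\sigma/2}
\quad\text{if }|t-s|\le1 .
\end{equation}

Consider the deterministic equation
\begin{equation}\label{3.3}
u_{t}=F(t,x,Du,D^{2}u)+\xi_{t}(t,Du),
\end{equation}
where $\xi_t=\partial\xi/\partial t$. We call the pair $(F,\xi)$
\emph{regular} if $\xi$ is an infinitely differentiable function of $t$
with values in $C^{3}$, and $F$ satisfies \eqref{2.4} with $\gamma=1$
and some constant in place of $K$. This assumption is only qualitative
and enters none of the estimates. The next lemma is proved in Section
\ref{s6}.

\begin{lemma}\label{l31}
Let $(F,\xi)$ be regular and satisfy \eqref{2.1}, \eqref{2.2}, and
\eqref{3.1}. Let $u$ be a continuous viscosity solution of \eqref{3.3}
in $(0,T]\times\bR^{d}$ that is $L$-Lipschitz in $x$. Then $u$ is
differentiable in $x$ and, for $0<s\le t\le T$,
\begin{equation}\label{3.4}
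|Du(t,x)-Du(s,y)|\le
N\Big(2^{m}\frac{|x-y|+|t-s|^{1/2}}{t\wedge1}\Big)^{\alpha},
\end{equation}
where $N$ and $\alpha\in(0,1)$ depend only on $d,\delta,K,L,\Lambda$.
\end{lemma}

The function $\xi$ that corresponds to \eqref{1.1} is
\begin{equation}\label{3.5}
\xi(t,p)=\int_{0}^{(t\vee0)\wedge T}H^{k}(s,p)\,dw^{k}_{s}.
\end{equation}
We regard it as a stochastic integral in $W^{4}_{d+1}(B_{R})$, for every
$R$. It is then continuous in $t$ with values in $C^{3}(B_{R})$, and it
can be differentiated in $p$ under the integral sign.

\begin{lemma}\label{l32}
The field \eqref{3.5} satisfies \eqref{3.1} almost surely, with a random
$m$ such that $Ee^{m}<\infty$ and a nonrandom $\Lambda$ depending only
on $d$, $L$, and the bounds for $H$.
\end{lemma}

\begin{proof}
Put $\cF_{s}=\cF_{0}$ for $s<0$. Let $I=[s,t]$ have length at most
$4^{-k}$, and let $X=2^{k}\osc_{I}\xi$. For fixed $p$, the derivatives of
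$\xi^{sr}(p)$ in $p$ of order at most four are martingales in $r\in I$
with quadratic variation at most $N4^{-k}$. By the Burkholder--Davis--Gundy
inequality and the embedding $W^{4}_{d+1}\subset C^{3}$, we have
$E(X^{q}|\cF_{s})\le(Nq)^{q/2}$ for all $q\ge d+1$. Hence
\begin{equation}\label{3.6}
E(e^{X}|\cF_{s})\le N_{1}.
\end{equation}

Fix $t$ and $n$. For $0\le i<n$ let $X_{i}$ be $2^{i}$ times the
oscillation of $\xi$ over $[t-4^{-i},t-4^{-i-1}]$, and let $X_{n}=S_{n}(t)$.
Then $S_{k}(t)\le\sum_{i=k}^{n}2^{k-i}X_{i}$, so that
$\sum_{k=0}^{n}S_{k}(t)\le2\sum_{i=0}^{n}X_{i}$. The intervals involved
do not overlap. Successive conditioning in \eqref{3.6} gives
$$
E\exp\Big(\frac12\sum_{k=0}^{n}S_{k}(t)\Big)\le N_{1}^{n+1}.
$$

If $t'$ is the least multiple of $4^{-n}$ with $t'\ge t$, then
$S_{k}(t)\le2S_{k-1}(t')$ for $1\le k\le n$. Also $S_{k}(t)=0$ unless
$t\in[0,T+1]$. Therefore $\Sigma_{n}:=\sup_{t}\sum_{k=1}^{n}S_{k}(t)$
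satisfies
$$
Ee^{\Sigma_{n}/4}\le(T+3)4^{n}N_{1}^{n+1}.
$$
Choose $\Lambda\ge4$ with $e^{\Lambda/4}\ge8N_{1}$. Then
$\sum_{n}Ee^{(\Sigma_{n}-\Lambda n)/4}<\infty$, and we can take
$m=\sup_{n}(\Sigma_{n}/\Lambda-n)_{+}$.
\end{proof}

To prove Theorem \ref{t1}, take $L=L_{0}+1$ and approximate $w$ by
mollifications of $w_{(t\vee0)\wedge T}$. The approximating equations have
the form \eqref{3.3} with regular pairs. By Lemma \ref{l32} they satisfy
\eqref{3.1} with the same $\Lambda$ and $m$. Their solutions are
$L_{0}$-Lipschitz in $x$, by the comparison principle and translation
invariance. So they satisfy \eqref{3.4}, and by the Arzel\`a--Ascoli
theorem so does their limit. This is \eqref{2.3} with $\Theta=N2^{m}$.

\begin{remark}\label{r3}
Lemma \ref{l31} becomes false if the right-hand side of \eqref{3.1} is
replaced by $\Lambda n\log(n+1)$. Let $d=1$, and for $t\in[0,1)$ put
$$
\ell=\sqrt{1-t},\quad k=10+4\log\Big(1+\log\frac1{1-t}\Big),
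\quad w(t)=\int_{0}^{t}\frac{k}{\ell}\,ds.
$$
The modulus of continuity of $w$ on $[0,1]$ is
$O(\sqrt h\log\log(1/h))$. Solve
$$
u_{t}=u_{xx}+\tfrac12u_{x}^{2}\,w',\quad u(0,x)=\log\cosh x,
$$
for $t<1$. Then $v=u_{x}$ is odd in $x$, $|v|\le1$, and
$v_{t}=v_{xx}+w'vv_{x}$.

Define $A(t)$ by $A(0)=1$ and $A'=-\ell^{-2}e^{-k/2}$, so that
$A\ge1-e^{-5}>1/2$. Let $V=A\tanh z$, where $z=x/\ell\geq0$.
Since $z\le(1+z)\tanh z$,
\begin{align*}
V_{t}-V_{xx}-w'VV_{x}
&=A'\tanh z+\frac{A\,(z/2+(2-kA)\tanh z)}{\ell^{2}\cosh^{2}z}\\
&\le\frac{\tanh z}{\ell^{2}}
\Big(-e^{-k/2}+\frac{(z/2-k/4)_{+}}{\cosh^{2}z}\Big)\le0 .
\end{align*}
The last inequality holds because $z/(2\cosh^{2}z)\le e^{-z}$.
By comparison on the half-line, $v\ge\frac12\tanh(x/\ell)$ for $x\ge0$.
Thus $u_{x}$ develops a jump at $x=0$ as $t\uparrow1$.
\end{remark}

\section{Proof of Theorem \ref{t2}}\label{s4}

For $s<t$, with $p=Du(s,x)$ and $M=D^{2}u(s,x)$, introduce the remainder
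\begin{align*}
\cR_{st}[u](x)={}&u(t,x)-u(s,x)-\int_{s}^{t}F[u](r,x)\,dr\\
&-\xi^{st}(p)-\tfrac12M\xi^{st}_{p}(p)\cdot\xi^{st}_{p}(p).
\end{align*}
It makes sense without any differentiability of $\xi$ in $t$.
The following estimate is proved in Section \ref{s7}.

\begin{lemma}\label{l41}
In the setting of Lemma \ref{l31} assume that (a) or (b) holds, that $F$
and $u$ are smooth, and that $D^{2}u$ is bounded. Then there is
$\beta=\beta(d,\delta,K,\gamma,L,\Lambda)>0$ such that, for
$0<\tau\le s<t\le T$,
\begin{equation}\label{4.1}
\|(Du,D^{2}u)\|_{C^{\beta}([\tau,T]\times\bR^{d})}\le N,\quad
|\cR_{st}[u]|\le N(t-s)^{1+\beta}.
\end{equation}
Here $N$ depends only on $d,\delta,K,\gamma,L,\Lambda,m,\tau,T$.
\end{lemma}

The next two lemmas give uniqueness. In both of them we fix
$0<\tau<t\le T$ and consider the following property: there are
$N,c>0$ such that, for all large $n$ and $h=(t-\tau)/n$,
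\begin{equation}\label{4.2}
|\cR_{s,s+h}[u](x)|\le Nh^{1+c}\quad\text{if }
s=\tau+ih,\ 0\le i<n,\ |x|\le2n .
\end{equation}

\begin{lemma}\label{l42}
Let $F$ satisfy \eqref{2.1} and \eqref{2.2}, and let $\xi$ satisfy
\eqref{3.2} for all $\sigma<1$. Let $u^{1},u^{2}$ have property
\eqref{4.2}, with $|Du^{i}|\le L$ and
$Du^{i},D^{2}u^{i}\in C^{\beta}([\tau,t]\times\bR^{d})$. Then
$v=u^{1}-u^{2}$ satisfies $\sup v(t,\cdot)\le\sup v(\tau,\cdot)$.
\end{lemma}

\begin{proof}
Put $\nu=h^{\sigma/2}$, where $\sigma<1$ and $\sigma(2+\beta)>2$.
We decrease $c>0$ when necessary. Take $s,x$ as in \eqref{4.2}, write
$\xi=\xi^{s,s+h}$, and evaluate all derivatives of $u^i$ and $v$ at $(s,x)$.
Applying \eqref{2.1} and \eqref{2.2} to the average of $F$ over $[s,s+h]$,
we get
$$
\int_{s}^{s+h}(F[u^{1}]-F[u^{2}])(r,x)\,dr
=ha:D^{2}v+O(h|Dv|)+O(h^{1+\beta})
$$
with $a\in\bS_{\delta}$. Next,
$$
\xi(Du^{1})-\xi(Du^{2})=\theta\cdot Dv,\quad
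\theta:=\int_{0}^{1}\xi_{p}(Du^{2}+\lambda Dv)\,d\lambda=O(\nu),
$$
and $\xi_{p}(Du^{i})=\theta+O(\nu|Dv|)$. Subtracting the two expansions,
we find a vector $\theta'=O(\nu^{2})$ such that
$$
v(s+h,x)=v(s,x)+(\theta+\theta')\cdot Dv
+\tfrac12D^{2}v\,\theta\cdot\theta+ha:D^{2}v+O(h^{1+c}).
$$

Take a probability measure $\mu$ on $B_{N\sqrt h}$ with mean zero and
covariance $2ha$. By Taylor's formula the right-hand side equals
$$
\int v(s,x+\theta+\theta'+y)\,\mu(dy)+O(\nu^{2+\beta})+O(h^{1+c}).
$$
Hence $v(s+h,x)\le\sup_{B_{1}(x)}v(s,\cdot)+Nh^{1+c}$ for large $n$.
After $n$ steps we obtain $v(t,x)\le\sup v(\tau,\cdot)+Nh^{c}$ for
$|x|\le n$. It remains to let $n\to\infty$.
\end{proof}

\begin{lemma}\label{l43}
Let $\xi$ be given by \eqref{3.5}. Then every classical solution has
property \eqref{4.2} almost surely.
\end{lemma}

\begin{proof}
Let $\vartheta$ be the infimum of the times $r\geq\tau$ for which the norm of
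$(Du,D^{2}u)$ in $C^{\beta}([\tau,r]\times\bR^{d})$ exceeds a given
constant. It is a stopping time, and it suffices to argue on
$\{\vartheta\ge t\}$. We say that a quantity depending on $r\in(s,s+h]$
is $\tilde O(h^{b})$ if its product with $I_{r\le\vartheta}$ has
$L_{q}(\Omega)$-norm at most $N_{q}h^{b}$ for every $q<\infty$, uniformly in
$r,s,x$. The stochastic integral from $s$ to $r$ of a predictable
$\ell_2$-valued $\tilde O(h^{b})$ is $\tilde O(h^{b+1/2})$.

Let $p=Du(s,x)$ and $M=D^{2}u(s,x)$. Apply to \eqref{1.2} the symmetric
difference quotients in $x$ with step $\sqrt h$. The quotients of $u$
differ from $Du$ by $\tilde O(h^{(1+\beta)/2})$. Those of the drift are
$\tilde O(h^{(\beta-1)/2})$. Those of $H(r,Du)$ equal
$MH_{p}(r,p)+\tilde O(h^{\beta/2})$. Therefore
$$
Du(r,x)=p+M\xi^{sr}_{p}(p)+\tilde O(h^{(1+\beta)/2}),
$$
$$
H(r,Du(r,x))=H(r,p)+H_{p}(r,p)\cdot M\xi^{sr}_{p}(p)
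+\tilde O(h^{(1+\beta)/2}).
$$
Substitute the last relation into \eqref{1.2} and compare the result
with It\^o's formula for
$\frac12M\xi^{sr}_{p}(p)\cdot\xi^{sr}_{p}(p)$. This gives
$$
\cR_{s,s+h}[u](x)=\tilde O(h^{1+\beta/2}).
$$

By its definition, $\cR_{s,s+h}[u]$ is $\beta$-H\"older in $x$ on unit
balls, with a finite random constant independent of $s$, $h$, and the ball.
The ball $B_{2n}$ has an $h^{2/\beta}$-net whose size is polynomial in $n$.
Chebyshev's inequality with large $q$ and the Borel--Cantelli lemma yield
\eqref{4.2} with $c=\beta/4$ on the net, and hence on $B_{2n}$.
\end{proof}

Lemma \ref{l32} gives \eqref{3.2} almost surely for all integers $L$.
So we can apply Lemmas \ref{l42} and \ref{l43} to two classical solutions,
with rational $\tau$ and $t$. Letting $\tau\downarrow0$ proves uniqueness.
We prove existence in four steps.

\emph{Step 1. Approximation.}
Multiply $H$ by a smooth function of $p$ that equals one on $B_{3L/2}$ and
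vanishes outside $B_{2L}$. The constant $L$ is specified below. The solution
we construct has $|Du|\le L$, so this change is harmless. Put $F(t)=F(0)$
for $t<0$.

Let $F^{n}$ and $\xi^{n}$ be mollifications of $F$ and of \eqref{3.5} in
all variables, with kernels that involve only past values of time. They
satisfy \eqref{2.1}, \eqref{2.2}, \eqref{3.1}, and (a) or (b), uniformly
in $n$ and with a larger $K$. Also $\xi^{n}(0,\cdot)=0$. Let $u^{n}_{0}$ be
mollified truncations of $u_{0}$ converging to it locally uniformly.

For fixed $\omega$ and $n$, the function $F^{n}+\xi^{n}_{t}$ is smooth,
uniformly elliptic, and convex or concave in $M$. It and its derivatives
of orders one and two in $(t,x,p)$ are $O(1+|p|+|M|)$, and the first
derivatives of $F^{n}_{M}$ in $(t,x,p)$ are bounded. For such equations
the Cauchy problem with initial value in $C^{3}(\bR^d)$ has a unique solution
that is bounded and H\"older continuous on $[0,T]\times\bR^{d}$ together
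with $u_{t},Du,D^{2}u$ (see Section 6.4 of \cite{Kr87} and Chapter XIV of
\cite{Li}). Denote the solution with initial value $u^{n}_{0}$ by $u^{n}$.
It is smooth for $t>0$. It is adapted, by uniqueness and continuous
dependence on the data.

Differentiating the equation, we see that $V=|Du^{n}|^{2}$ satisfies
$$
V_{t}-F^{n}_{M}:D^{2}V-(F^{n}_{p}+\xi^{n}_{tp})\cdot DV
\le2Du^{n}\cdot F^{n}_{x}-2\delta|D^{2}u^{n}|^{2}\le N(1+V)
$$
with $N=N(d,\delta,K)$. By the maximum principle,
$|Du^{n}|\le L:=e^{NT}(1+L_{0})$. If $F$ is independent of $x$, then
$|Du^{n}|\le L_{0}$.

\emph{Step 2. The initial value.}
Fix $t_{1}>0$ and $x_{0}$. For $t\le t_{1}$ set
$$
\rho=\sqrt{t_{1}}+\sup_{s\le t_{1}}\|\xi(s,\cdot)\|,\quad
\phi(t,x)=\max_{p}\big[p\cdot(x-x_{0})+\xi^{n}(t,p)-\rho|p|^{2}\big].
$$
The Hessian in $p$ of the expression in brackets is at most $-\rho I$.
Hence $\phi$ is smooth, $\phi_{t}=\xi^{n}_{t}(t,D\phi)$, and
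$0\le D^{2}\phi\le\rho^{-1}I$. Moreover, $\phi$ grows quadratically in $x$,
$$
\phi(0,x)\ge L|x-x_{0}|-\rho L^{2},\quad\text{and}\quad\phi(t,x_{0})\le\rho.
$$
It follows that, for suitable $N$, the function
$$
u^{n}-u^{n}_{0}(x_{0})-\phi-\rho L^{2}-N(1+\rho^{-1})t
$$
has no positive maximum on $[0,t_1]\times\bR^d$. Indeed, at such a maximum
$t>0$ and $D\phi=Du^{n}$, so the terms containing $\xi^{n}_{t}$ cancel and
$u^{n}_{t}-\phi_{t}<N(1+\rho^{-1})$. The same argument applies to
$-u^{n}$. Thus
\begin{equation}\label{4.3}
|u^{n}(t_{1},x_{0})-u^{n}_{0}(x_{0})|\le N(\rho+t_{1}),
\end{equation}
and the right-hand side tends to zero as $t_{1}\downarrow0$.

\emph{Step 3. Convergence.}
By Lemmas \ref{l31} and \ref{l41} and \eqref{4.3}, for almost every
$\omega$ the sequence $u^{n}$ is precompact for locally uniform
convergence on $[0,T]\times\bR^d$. The same is true of $Du^{n}$ and
$D^{2}u^{n}$ on $(0,T]\times\bR^d$.

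The $F^{n}$ are locally Lipschitz in $(p,M)$, uniformly in $n$, and
converge to $F$ in $L_{1}(0,T)$ for fixed $(x,p,M)$. Hence every limit point
$u$ satisfies \eqref{3.4} and \eqref{4.1}, with $\cR$ constructed from $F$
and $\xi$. By \eqref{4.3} it also has property (i). Lemma \ref{l42} shows
that there is only one limit point. So the whole sequence converges, and
$u$ is adapted.

\emph{Step 4. It\^o's equation.}
Fix $x$ and a partition $\{s_{i}\}$ of $[\tau,t]$, and let its mesh tend
to zero. By \eqref{4.1}, $\sum_{i}\cR_{s_{i}s_{i+1}}[u](x)\to0$. The variables
$p_{i}=Du(s_{i},x)$ and $M_{i}=D^{2}u(s_{i},x)$ are $\cF_{s_{i}}$-measurable.
Since $Du$ is continuous,
$$
\sum_{i}\xi^{s_{i}s_{i+1}}(p_{i})
=\sum_{i}\int_{s_{i}}^{s_{i+1}}H^{k}(r,p_{i})\,dw^{k}_{r}
\to\int_{\tau}^{t}H^{k}(r,Du(r,x))\,dw^{k}_{r}
$$
in probability. The variables
$$
M_{i}\xi^{s_{i}s_{i+1}}_{p}(p_{i})\cdot\xi^{s_{i}s_{i+1}}_{p}(p_{i})
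-\int_{s_{i}}^{s_{i+1}}M_{i}H^{k}_{p}(r,p_{i})\cdot H^{k}_{p}(r,p_{i})\,dr
$$
become, after truncating the $M_{i}$, martingale differences with variances
$O((s_{i+1}-s_{i})^{2})$. Their sum therefore tends to zero in probability.
In the limit we obtain \eqref{1.2}, and Theorem \ref{t2} follows.

\section{A maximum principle for the gradient}\label{s5}

In this section $\Lambda_{0},K_{0}\ge1$ and $\eta>0$ are constants and
$R=4\Lambda_{0}+4$. We take a regular pair $(F,\xi)$ such that \eqref{2.1}
holds and, for $t\in[-1,0]$ and $|p|,|p'|\le1$,
\begin{equation}\label{5.1}
\begin{gathered}
\|\xi(t,\cdot)\|_{C^{3}(B_{2})}\le\Lambda_{0},\quad |F(t,x,p,0)|\le\eta,\\
|F(t,x,p,M)-F(t,x',p,M)|\le\eta(1+|M|)|x-x'|,\\
|F(t,x,p,M)-F(t,x,p',M)|\le(\eta+K_{0}|M|)|p-p'|.
\end{gathered}
\end{equation}
The function $u$ is continuous on $[-1,0]\times B_{R+1}$, is
$1$-Lipschitz in $x$ there, and is a viscosity solution of \eqref{3.3} in
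the interior.

The characteristics of the equation $u_{t}=\xi_{t}(t,Du)$ conserve $p$ and
$$
Y(t,x,p)=x+\xi_{p}(t,p),\quad Z(t,x,z,p)=z-p\cdot x-\xi(t,p),
$$
where $z$ and $p$ stand for $u$ and $Du$. Given a function
$\psi(t,y,\zeta,p)$, put
$$
\Psi(t,x,z,p)=\psi(t,Y,Z,p).
$$
Then $\Psi_{z}=\psi_{\zeta}$ and $\Psi_{x}+p\Psi_{z}=\psi_{y}$. Consequently
\begin{equation}\label{5.2}
\Psi_{t}-\xi_{tp}\cdot(\Psi_{x}+p\Psi_{z})+\xi_{t}\Psi_{z}=\psi_{t}.
\end{equation}
This identity is what removes $\xi_{t}$ from the estimates.

\begin{theorem}\label{t5}
Let the norm of $\psi$ in $C^{2}([-1,0]\times\bR^{2d+1})$ be at most $A$,
and let
\begin{equation}\label{5.3}
\psi_{t}-a:\psi_{yy}\le-1\quad\text{for all }a\in\bS_{\delta}.
\end{equation}
Assume that $\Psi(t,x,u(t,x),p)\le0$ for all unit vectors $p$ and all
$(t,x)\in[-1,0]\times B_{R}$ with $t=-1$ or $|x|=R$. There is
$\varepsilon=\varepsilon(d,\delta,K_{0},\Lambda_{0},A)\in(0,1/8]$ such
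that, if $\eta\le\varepsilon^{2}$, then
\begin{equation}\label{5.4}
|Du|^{2}+2\varepsilon\Psi(t,x,u,Du)\le1
\end{equation}
at all points of $(-1,0)\times B_{R}$ where $u$ is differentiable in $x$.
\end{theorem}

\begin{proof}
Constants $N$ in this proof depend only on $d,\delta,K_{0},\Lambda_{0},A$.

\emph{Step 1. Doubling the variables.}
Multiply $\Psi$ by a cut-off function of $p$ that equals one on $B_{3/2}$ and
is supported inside $B_{2}$, and keep the same notation. For $|x|\le R$,
$\Psi$ and its derivatives in $(x,z,p)$ of orders one and two are bounded
by $N$. For small $\varepsilon$, the function
$\Phi=|p|^{2}/2+\varepsilon\Psi$ is uniformly convex in $p$. Its
Legendre transform
$$
\Gamma(t,x,z,e)=\max_{p}\,[e\cdot p-\Phi(t,x,z,p)]
$$
is twice continuously differentiable. The maximum is attained at
$\pi=\Gamma_{e}$, and
\begin{equation}\label{5.5}
\begin{gathered}
(\Gamma_{t},\Gamma_{x},\Gamma_{z})
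=-\varepsilon(\Psi_{t},\Psi_{x},\Psi_{z}),\\
\Gamma''[V,\dot e]=\max_{\dot p}\big(2\dot e\cdot\dot p-\Phi''[V,\dot p]\big).
\end{gathered}
\end{equation}
Here $V$ is a direction in the variables $(x,z)$, double primes denote
second directional derivatives, and the right-hand sides are taken at
$p=\pi$.

For small $h,\iota>0$ and $e=(x'-x)/h$ consider
$$
W(t,x,x')=\frac{u(t,x')-u(t,x)}{h}-\Gamma(t,x,u(t,x),e)+\frac{\iota}{t}
$$
on the set where $-1\le t<0$, $|x|\le R$, and $|e|\le3$. Suppose that
\eqref{5.4} fails at some point. Taking $e=\Phi_{p}(t,x,u,Du)$ at that
point, we see that $\sup W>1/2$ for some $\iota$ and all small $h$.

Let $\hat e$ be a unit vector with $e\cdot\hat e=|e|$. Since $u$ is
$1$-Lipschitz,
$$
W\le|e|-\Gamma\le\min\big\{\tfrac12+\varepsilon\Psi(t,x,u(t,x),\hat e),\
|e|-\tfrac12|e|^{2}+N\varepsilon\big\}.
$$
Thus $W\le1/2$ if $t=-1$, $|x|=R$, or $|e|=3$. Also $W\to-\infty$ as
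$t\uparrow0$. So $W$ attains its maximum only at interior points.

Now replace $u(t,x')$ in $W$ by the sup-convolution $u^{+}(t,x')$, and both
occurrences of $u(t,x)$ by the inf-convolution $u^{-}(t,x)$. The convolutions
are taken in $(t,x)$. If their parameter is small, the maximum points stay
in a compact interior set. Near them $|Du^{\pm}|\le1$ and, almost
everywhere,
\begin{equation}\label{5.6}
\pm\big(u^{\pm}_{t}-F[u^{\pm}]-\xi_{t}(t,Du^{\pm})\big)
\le o(1)(1+|D^{2}u^{\pm}|).
\end{equation}
Here and below $o(1)$ is a quantity that can be made arbitrarily small
while $\varepsilon,\iota,h$ stay fixed.

Since $z+h\Gamma$ increases in $z$, the modified $W$ is locally semiconvex.
We use Aleksandrov's theorem and Jensen's lemma (Theorem A.2 and Lemma A.3
of \cite{CIL}). They provide a point $(t,x,x')$, as close to a maximum point
as we like, with the following properties: $u^{+}$ is twice differentiable
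at $(t,x')$, $u^{-}$ is twice differentiable at $(t,x)$, \eqref{5.6} holds
at these points, the gradient of $W$ is $o(1)$, and its Hessian is at most
$o(1)I$.

Denote by $p',M'$ the spatial derivatives of $u^{+}$ at $(t,x')$, and by
$p,M$ those of $u^{-}$ at $(t,x)$. From now on $\Psi$, $\psi$, and their
derivatives are evaluated at the point corresponding to
$(t,x,u^{-}(t,x),\pi)$. Put $\kappa=1-h\varepsilon\Psi_{z}$.

\emph{Step 2. First-order conditions.}
By \eqref{5.5},
$$
p'=\pi+o(1),\quad p'-p=-h\varepsilon(\Psi_{x}+p\Psi_{z})+o(1),
$$
$$
u^{+}_{t}-\kappa u^{-}_{t}\ge-h\varepsilon\Psi_{t}-o(1).
$$
In particular, $|p-p'|+|p-\pi|\le Nh\varepsilon$, and the cut-off function
equals one near $\pi$. Identity \eqref{5.2} gives
$$
\varepsilon\Psi_{t}+h^{-1}[\xi_{t}(t,p')-\kappa\xi_{t}(t,p)]
\le\varepsilon\psi_{t}+Ch+o(1),
$$
where $C$ may depend on $\xi_{t}$ but is independent of $h$. Together with
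\eqref{5.6} this yields
\begin{equation}\label{5.7}
0\le\varepsilon\psi_{t}+h^{-1}J+Ch+o(1)(1+|M|+|M'|),
\end{equation}
where $J=F(t,x',p',M')-\kappa F(t,x,p,M)$.

\emph{Step 3. Second-order conditions.}
For $v,v'\in\bR^{d}$ put $V=(v,p\cdot v)$ and $\dot e=(v'-v)/h$.
The bound on the Hessian of $W$ implies that
$$
M'v'\cdot v'-\kappa Mv\cdot v
\le h\Gamma''[V,\dot e]+o(1)(|v|^{2}+|v'|^{2}).
$$
With the last argument fixed at $\pi$, the functions $Y$ and $Z$ are affine
in $(x,z)$. Their derivatives along $V$ are $v$ and $(p-\pi)\cdot v$.
Hence
\begin{align*}
\Phi''[V,\dot p]
&\ge|\dot p|^{2}+\varepsilon\psi_{yy}v\cdot v
-N\varepsilon\big(|p-\pi|\,|v|^{2}+|v|\,|\dot p|+|\dot p|^{2}\big)\\
&\ge\tfrac12|\dot p|^{2}+\varepsilon\psi_{yy}v\cdot v
-N\varepsilon^{2}|v|^{2}
\end{align*}
for small $\varepsilon$. By \eqref{5.5}, it follows that
\begin{equation}\label{5.8}
M'v'\cdot v'-\tilde Mv\cdot v\le\frac3h|v'-v|^{2},\quad
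\tilde M:=\kappa M-h\varepsilon\psi_{yy}+Nh\varepsilon^{2}I .
\end{equation}

Taking $v'=v$ shows that $M'\le\tilde M$. Set $b=h^{-1}\tr(\tilde M-M')\ge0$.
Next let $v$ be a unit eigenvector of $M'$ with eigenvalue $\mu$, and take
$v'=(1+h\sqrt\varepsilon\operatorname{sign}\mu)v$. Then \eqref{5.8} gives
$|\mu|h\sqrt\varepsilon\le hb+3h\varepsilon$. Since $|\tilde M-M'|\le hb$,
we conclude that
\begin{equation}\label{5.9}
|M|+|M'|\le N(b/\sqrt\varepsilon+\sqrt\varepsilon).
\end{equation}

\emph{Step 4. Conclusion.}
Write $F(\cdot)=F(t,x,p,\cdot)$. By \eqref{2.1}, \eqref{5.1}, and
$\eta\le\varepsilon^{2}$, there is $a\in\bS_{\delta}$ such that
\begin{align*}
F(t,x',p',M')-F(M')&\le Nh(\varepsilon^{2}+\varepsilon|M'|),\\
F(M')-F(\tilde M)&\le-\delta hb,\\
F(\tilde M)-F(M)&\le-h\varepsilon\,a:\psi_{yy}
+Nh(\varepsilon^{2}+\varepsilon|M|),\\
(1-\kappa)F(M)&\le Nh(\varepsilon^{2}+\varepsilon|M|).
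\end{align*}
The left-hand sides add up to $J$. Make the $o(1)$ in \eqref{5.7} smaller
than $\varepsilon^{2}$ and use \eqref{5.3} and \eqref{5.9}. We arrive at
$$
0\le-\varepsilon-\delta b+N_{1}\sqrt\varepsilon\,(b+\varepsilon)+Ch .
$$
If $\varepsilon$ is chosen so that $N_{1}\sqrt\varepsilon\le\delta/2$,
this is impossible for small $h$.
\end{proof}

\begin{lemma}\label{l52}
There are $\eta_{0}>0$ and $\theta\in(1/2,1)$, depending only on
$d,\delta,K_{0},\Lambda_{0}$, with the following property. If
$\eta\le\eta_{0}$, then for some $c\in\bR^{d}$ the function
$u(t,x)-c\cdot x$ is $\theta$-Lipschitz in $x$ on $[-1/2,0]\times B_{1}$.
\end{lemma}

\begin{proof}
Let $e_{1},\dots,e_{d}$ be the basis vectors and set
$$
q^{i}=u(-1,e_{i})-u(-1,0),\quad \rho=(8\sqrt d\,R)^{-1}.
$$
Take $(t_{1},x_{1})\in[-1/2,0)\times B_{1}$ at which
$p_{1}=Du(t_{1},x_{1})$ exists, and take
$x_{*}\in\{0,e_{1},\dots,e_{d}\}$. Put
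$\zeta_{1}=Z(t_{1},x_{1},u(t_{1},x_{1}),p_{1})$. Let $y(t)$ be the affine
function with
$$
y(-1)=Y(-1,x_{*},p_{1}),\quad y(t_{1})=Y(t_{1},x_{1},p_{1}).
$$
On $[-1,0]$ we have $|y(t)|\le3(1+\Lambda_{0})$ and $|y'(t)|\le R$. Define
$$
g=\Big(1-\frac{|y-y(t)|^{2}}{\rho^{2}}\Big)_{+},\quad
\chi=\Big(1-\frac{|p-p_{1}|^{2}+|\zeta-\zeta_{1}|^{2}}{\rho^{2}}\Big)_{+},
$$
$$
\psi=2e^{\lambda(t_{1}-t)}g^{3}\chi^{3}-(t+1).
$$
For $a\in\bS_{\delta}$, direct differentiation gives
$$
-\lambda g^{3}+(g^{3})_{t}-a:(g^{3})_{yy}
\le g(-\lambda g^{2}+Ng-24\delta\rho^{-2}).
$$
This is nonpositive if $\lambda=\lambda(d,\delta,\Lambda_{0})$ is large.
So $\psi$ satisfies \eqref{5.3}, and its $C^{2}$-norm is at most
$A(d,\delta,\Lambda_{0})$. Take $\varepsilon$ from Theorem \ref{t5} and
set $\eta_{0}=\varepsilon^{2}$. We claim that
\begin{equation}\label{5.10}
|p_{1}|^{2}>1-2\varepsilon\quad\Longrightarrow\quad|p_{1}-q|\le1/4 .
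\end{equation}

Suppose $|p_{1}|^{2}>1-2\varepsilon$. Since $\Psi(t,x,u,Du)\ge1$ at
$(t_{1},x_{1})$, inequality \eqref{5.4} fails there. Hence the boundary
hypothesis of Theorem \ref{t5} is violated. This cannot happen at $|x|=R$,
where $|Y-y(t)|\ge1$. So there are $x\in B_{R}$ and a unit vector $p$ with
$\Psi(-1,x,u(-1,x),p)>0$. In particular,
$$
|Y(-1,x,p)-y(-1)|<\rho,\quad|p-p_{1}|<\rho,
$$
$$
|u(-1,x)-p\cdot x-\xi(-1,p)-\zeta_{1}|<\rho .
$$
The first two inequalities give $|x-x_{*}|\le(1+\Lambda_{0})\rho$.
The third then gives
$$
|u(-1,x_{*})-p_{1}\cdot x_{*}-\xi(-1,p_{1})-\zeta_{1}|\le R\rho .
$$
The number $\xi(-1,p_1)+\zeta_{1}$ does not depend on $x_{*}$.
Comparing $x_{*}=e_{i}$ with $x_{*}=0$, we get $|q^{i}-p_{1}^{i}|\le2R\rho$.
This proves \eqref{5.10}.

If $|p_{1}|^{2}\le1-2\varepsilon$ for all $(t_{1},x_{1})$, take $c=0$.
Otherwise $|q|\le5/4$, and we take $c=\varepsilon q/2$. In the latter case,
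if $|p_{1}|^{2}\le1-2\varepsilon$, then $|p_{1}-c|\le1-3\varepsilon/8$.
If $|p_{1}|^{2}>1-2\varepsilon$, then $p_{1}\cdot q\ge1/2$ by \eqref{5.10},
and $|p_{1}-c|^{2}\le1-\varepsilon/4$. So the assertion holds with
$\theta=1-\varepsilon/8$ for $t<0$, and by continuity for $t=0$.
\end{proof}

\section{Proof of Lemma \ref{l31}}\label{s6}

We use Section \ref{s5} with $\Lambda_{0}=4\Lambda L^{2}$ and $K_{0}=1+KL$.
Let $j$ be the least integer with $2^{j}\ge R+1$. Fix $(t_{0},x_{0})$,
and let $k_{0}\ge1$ be the least integer with $4^{-k_{0}}<t_{0}$.
For $k\ge k_{0}$ put
$$
C_{k}=[t_{0}-4^{-k},t_{0}]\times B_{(R+1)2^{-k}}(x_{0}).
$$
Let $\rho_{k}$ be the least number such that, for some $q\in\bR^d$, the
function $u-q\cdot x$ is $\rho_{k}$-Lipschitz in $x$ on $C_{k}$.
The sequence $\rho_{k}$ is nonincreasing and $\rho_{k}\le L$. Replacing $q$
by its projection onto $B_{L}$, we may assume that $|q|\le L$.

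Call $k$ \emph{good} if $S_{k}(t_{0})\le2\Lambda$. We claim that for good $k$
\begin{equation}\label{6.1}
\rho_{k+j}\le\max(\theta\rho_{k},N_{0}2^{-k}),
\end{equation}
where $N_{0}=N_{0}(d,\delta,K,L,\Lambda)$. Write $r=2^{-k}$ and
$\rho=\rho_{k}$. We may assume that $\rho>N_{0}r$. Set
$\bar\xi(t,p)=\xi(t_{0}+r^{2}t,p)-\xi(t_{0},p)$ and
\begin{align*}
\hat u(t,x)&=(r\rho)^{-1}
\big[u(t_{0}+r^{2}t,x_{0}+rx)-rq\cdot x-\bar\xi(t,q)\big],\\
\hat\xi(t,p)&=(r\rho)^{-1}\big[\bar\xi(t,q+\rho p)-\bar\xi(t,q)\big],\\
\hat F(t,x,p,M)&=(r/\rho)F(t_{0}+r^{2}t,x_{0}+rx,q+\rho p,\rho M/r).
\end{align*}
Then $\hat u$ solves \eqref{3.3} with $(\hat F,\hat\xi)$, and it is
$1$-Lipschitz in $x$ on $[-1,0]\times B_{R+1}$. Since $k$ is good and
$\rho\le L$, we have $\|\hat\xi(t,\cdot)\|_{C^{3}(B_{2})}\le\Lambda_{0}$.
Since $r/\rho<1/N_{0}$ and $r<L/N_{0}$, conditions \eqref{2.2} imply the
rest of \eqref{5.1} with $\eta=N(K,L)/N_{0}$. For large $N_{0}$, Lemma
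\ref{l52} applies and gives \eqref{6.1}.

By \eqref{3.1}, at most $(n+m)/2$ of the numbers $1,\dots,n$ are not good.
So $[k_{0},n]$ contains at least $(n-m-2k_{0})/2$ good numbers. Among them
choose $k_{1}<\dots<k_{l}$ with
$$
k_{i+1}\ge k_{i}+j,\quad l\ge(n-m-2k_{0})/(2j).
$$
Since $2^{-k_{i}}\le\theta^{i}$, induction in \eqref{6.1} gives
$\rho_{k_{i}+j}\le(L+N_{0})\theta^{i}$. Define $\alpha$ by
$2^{-2j\alpha}=\theta$. Then, for $n\ge k_{0}$,
$$
\rho_{n+j}\le N(2^{m}4^{k_{0}}2^{-n})^{\alpha}
\le N\Big(\frac{2^{m}2^{-n}}{t_{0}\wedge1}\Big)^{\alpha}.
$$

In particular $\rho_{n}\to0$, so $u(t_{0},\cdot)$ is differentiable at the
arbitrary point $x_{0}$. If $s\le t_{0}$, $n\geq k_0$, and
$|x_{0}-y|+|t_{0}-s|^{1/2}\le2^{-n-j}$, then
$$
|Du(t_{0},x_{0})-Du(s,y)|\le2\rho_{n+j}.
$$
This proves \eqref{3.4} for distances up to $2^{-k_{0}-j}$. For larger
distances it follows from $|Du|\le L$.

\section{Proof of Lemma \ref{l41}}\label{s7}

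Suppose that $|D^{2}u|\le\mu$. Then the characteristics of the noise do not
cross in cylinders of radius almost $\mu^{-1}$, and there the noise can be
removed. On the other hand, by \eqref{3.4} the size of $D^{2}u$ is
determined at the much smaller scale $\mu^{-1/(1-\alpha)}$. We work between
these two scales.

\begin{lemma}\label{l71}
Let $u$ be as in Lemma \ref{l41}, let $I$ be an interval containing $t_{0}$,
and write $\bar\xi(t,\cdot)=\xi^{t_{0}t}$. Assume that $|D^{2}u|\le\mu$ and
$\mu\|\bar\xi(t,\cdot)\|\le1/2$ for $t\in I$. Then for $t\in I$ the map
$x\mapsto y=x+\bar\xi_{p}(t,Du(t,x))$ is a diffeomorphism of $\bR^{d}$.
The function
$$
v(t,y)=u(t,x)-\bar\xi(t,Du(t,x))+Du(t,x)\cdot\bar\xi_{p}(t,Du(t,x))
$$
coincides with $u$ for $t=t_{0}$ and satisfies
\begin{equation}\label{7.1}
v_{t}=F[u],\quad Dv=Du,\quad
D^{2}v=D^{2}u\,(I+\bar\xi_{pp}D^{2}u)^{-1}.
\end{equation}
Here the left-hand sides are taken at $(t,y)$ and the right-hand sides at
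$(t,x)$. In particular, $|D^{2}v-D^{2}u|\le2\mu^{2}\|\bar\xi(t,\cdot)\|$.
\end{lemma}

Indeed, $y-x$ is $1/2$-Lipschitz in $x$. By \eqref{3.3},
$$
dv=du-\bar\xi_{t}\,dt+Du\cdot d(y-x)=F[u]\,dt+Du\cdot dy .
$$
This gives the first two relations in \eqref{7.1}. The third follows by
differentiating the second.

We also need a pointwise Schauder estimate. It is a version of results of
Caffarelli \cite{Ca89} and Wang \cite{Wa}. We give the argument in order to
cover both (a) and (b).

\begin{lemma}\label{l72}
Let a smooth $G(t,M)$ satisfy \eqref{2.1}. Assume that it is either
independent of $t$ and convex or concave, or affine in $M$. There is
$\beta_{0}=\beta_{0}(d,\delta)\in(0,1)$ such that the following holds for
$\beta\in(0,\beta_{0})$. Let $v\in C^{1,2}(Q_{r})$, $p_{0}\in\bR^{d}$, and
$A>0$ satisfy
$$
|G(t,0)|\le A\quad\text{and}\quad|Dv-p_{0}|\le Ar\quad\text{in }Q_{r},
$$
$$
|v_{t}-G(t,D^{2}v)|\le A(s/r)^{\beta}\quad\text{in }Q_{s},\ 0<s\le r .
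$$
Then $|D^{2}v(0,0)|\le NA$. Moreover, in $B_{r}$ the function $v(0,\cdot)$
differs from its second-order Taylor polynomial at the origin by at most
$NAr^{-\beta}|x|^{2+\beta}$. Here $N=N(d,\delta,\beta)$.
\end{lemma}

\begin{proof}
After scaling and subtracting an affine function we may assume that $r=1$,
$p_{0}=0$, and $v(-1,0)=0$. For large $N$ the functions
$\pm v-A(1+|x|^{2}+N(t+1))$ have no positive maximum in $Q_{1}$. Indeed, they
are nonpositive for $t=-1$, their radial derivatives are negative for
$|x|=1$, and the remaining points are excluded by the equation. So
$|v|\le NA$.

Let $\cP$ be the set of functions
$$
P(t,x)=c+p\cdot x+\tfrac12Mx\cdot x+\int_{0}^{t}G(t',M)\,dt',
$$
and put $e(s)=\inf_{P\in\cP}\sup_{Q_{s}}|v-P|$. Then $e(1)\le NA$.

Let $f$ solve $f_{t}=G(t,D^{2}f)$ in $Q_{s}$, with $f=v$ on the parabolic
boundary. By the maximum principle, $|f-v|\le As^{2+\beta}$. For $P\in\cP$,
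the difference $f-P$ solves the equation with the operator
$G(t,M+\cdot)-G(t,M)$. This operator is of the same type as $G$ and
vanishes at zero. Interior estimates for $f-P$ give, for $\kappa\le1/2$,
$$
\inf_{P'\in\cP}\sup_{Q_{\kappa s}}|f-P'|
\le N\kappa^{2+\beta_{0}}\sup_{Q_{s}}|f-P|.
$$
In the first case, the existence of $f$ and the interior
$C^{1+\beta_{0}/2,2+\beta_{0}}$ estimate are the Evans--Krylov theorem
(see \cite{Kr87}, \cite{Li}). In the second case, $f-P$ solves a linear
equation with coefficients depending only on $t$. All its derivatives in
$x$, and their first derivatives in $t$, then have interior bounds that do
not depend on the regularity of the coefficients (cf.\ Section 5 of
\cite{Kr07}).

It follows that $e(\kappa s)\le N\kappa^{2+\beta_{0}}e(s)+NAs^{2+\beta}$.
Fixing a small $\kappa$ and iterating, we get $e(s)\le NAs^{2+\beta}$.
Thus on each ball $B_{s}$ the function $v(0,\cdot)$ is within
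$NAs^{2+\beta}$ of a quadratic polynomial, which for $s=1$ can be taken to
be zero. Summing the differences of these polynomials over dyadic $s$
gives both assertions.
\end{proof}

{\bf Proof of Lemma \ref{l41}}.
\emph{Step 1. The bound for $D^{2}u$.}
Take $\alpha$ from Lemma \ref{l31} and set
$$
\beta=\min(\alpha/2,\gamma,\beta_{0}/2,1/3),\quad\sigma=1-\beta/2 .
$$
Fix $(t_{0},x_{0})$ and put $p_{0}=Du(t_{0},x_{0})$ and
$T_{0}=(t_{0}\wedge1)^{-1}$. Suppose that $|D^{2}u|\le\mu$ for
$t\in[t_{0}/2,t_{0}]$, where $\mu\ge N_{1}T_{0}$. Let $r=\mu^{-1-\beta}$.
Then $\mu r^{\sigma}\le\mu^{-\beta^{2}}$. If $N_{1}$ is large, then
$r^{2}\le t_{0}/2$ and, by \eqref{3.2}, Lemma \ref{l71} applies on
$I=[t_{0}-r^{2},t_{0}]$.

Let $s\le r$ and $(t,y)\in Q_{s}(t_{0},x_{0})$. The corresponding point $x$
satisfies $|x-x_{0}|\le Ns^{\sigma}\le Ns^{1/2}$. By \eqref{3.4},
$$
|Dv(t,y)-p_{0}|=|Du(t,x)-p_{0}|\le NT_{0}s^{\beta}.
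$$
Take $G=F(t_{0},x_{0},p_{0},M)$ in case (a) and $G=F(t,x_{0},p_{0},M)$ in
case (b). By \eqref{7.1} and the assumptions on $F$,
$$
|v_{t}-G(t,D^{2}v)|\le NT_{0}\mu s^{\beta}+N\mu^{2}s^{\sigma}
\quad\text{in }Q_{s}(t_{0},x_{0}).
$$
So Lemma \ref{l72} applies with
$$
A=N(T_{0}r^{\beta-1}+T_{0}\mu r^{\beta}+\mu^{2}r^{\sigma})
\le NT_{0}\mu^{1-\beta^{2}}.
$$
Since $v(t_{0},\cdot)=u(t_{0},\cdot)$, we obtain
\begin{equation}\label{7.2}
|D^{2}u(t_{0},x_{0})|\le NT_{0}\mu^{1-\beta^{2}}.
\end{equation}

Now let $b=\beta^{-2}$ and $U=\sup(t\wedge1)^{b}|D^{2}u(t,x)|$. This is
finite by assumption. If $U\ge N_{1}$, then for every $t_{0}$ we can take
$\mu=(2T_{0})^{b}U$, and \eqref{7.2} gives $U\le NU^{1-\beta^{2}}$.
Hence $U\le N$ in any case.

\emph{Step 2. H\"older continuity.}
For $t_{0}\ge\tau$ we can now repeat Step 1 with a fixed $\mu$, and hence
with a fixed $r$. The second assertion of Lemma \ref{l72} then holds
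uniformly in $x_{0}$. This bounds $D^{2}u(t_{0},\cdot)$ in
$C^{\beta}(\bR^{d})$. By interpolation with \eqref{3.4}, $D^{2}u$ is also
H\"older continuous in $t$. This proves the first estimate in \eqref{4.1},
with a smaller exponent.

\emph{Step 3. The remainder.}
We may assume that $h=t-s$ is small. Apply Lemma \ref{l71} with $t_{0}=s$
and write $\xi=\xi^{st}$. Put $\nu=h^{\sigma/2}$, where now $\sigma<1$ is
taken sufficiently close to one, depending on $\beta$. Below, $c$ denotes
positive numbers depending only on $\beta$.

By \eqref{7.1} and Step 2, $D^{2}v(t,\cdot)$ is bounded in $C^{\beta}(\bR^d)$,
and for all $x$
\begin{equation}\label{7.3}
v(t,x)-u(s,x)=\int_{s}^{t}F[u](r,x)\,dr+O(h\nu^{\beta})=O(h).
\end{equation}
Interpolation gives
$$
|Dv(t,\cdot)-Du(s,\cdot)|\le Nh^{\frac{1+\beta}{2+\beta}},\quad
|D^{2}v(t,\cdot)-D^{2}u(s,\cdot)|\le Nh^{\frac{\beta}{2+\beta}}.
$$
Note that the first exponent is greater than $1/2$.

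Let $p=Du(s,x)$, $M=D^{2}u(s,x)$, $p'=Du(t,x)$, and $\theta=\xi_{p}(p')=O(\nu)$.
Then
$$
p'=Dv(t,x+\theta)=p+M\theta+O(h^{1/2+c}),\quad
\theta=\xi_{p}(p)+O(\nu^{2}).
$$
By the definition of $v$ and Taylor's formula,
\begin{align*}
u(t,x)&=v(t,x+\theta)-p'\cdot\theta+\xi(p')\\
&=v(t,x)-\tfrac12M\theta\cdot\theta+\xi(p)+\xi_{p}(p)\cdot M\theta
+O(h^{1+c})\\
&=v(t,x)+\xi(p)+\tfrac12M\xi_{p}(p)\cdot\xi_{p}(p)+O(h^{1+c}).
\end{align*}
Together with \eqref{7.3}, this gives the second estimate in \eqref{4.1}
after one more reduction of $\beta$. \qed

\medskip
{\bf Proof of Corollary \ref{c1}}.
Modify the leading coefficients for $|p|\ge L_{0}+1$ so that \eqref{2.1} and
\eqref{2.2} hold. Theorem \ref{t2} gives a classical solution with
$|Du|\le L_{0}$, which therefore solves the original equation. The proof of
uniqueness uses the assumptions on $F$ only for bounded $p$, so it applies
as well.

Fix $\omega$ and $t_{0}>0$. Passing to the limit in Lemma \ref{l71} along
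the $u^{n}$, we get a function $v$ on $[t_{0}-r^{2},t_{0}]\times\bR^{d}$,
for some $r>0$. It has H\"older continuous $v_{t},Dv,D^{2}v$, coincides with
$u$ for $t=t_{0}$, and satisfies
$$
v_{t}=F\big(Dv,\,D^{2}v\,(I-\bar\xi_{pp}(t,Dv)D^{2}v)^{-1}\big).
$$
For small $r$ the right-hand side is uniformly elliptic and smooth in
$(Dv,D^{2}v)$ on a convex set containing their values. All its derivatives
in these variables are H\"older continuous in $t$. Taking difference
quotients in $y$ and applying interior Schauder estimates repeatedly, we
conclude that $u(t_{0},\cdot)=v(t_{0},\cdot)$ is infinitely
differentiable. \qed

\end{document}
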